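\documentclass{amsart}
\usepackage{amssymb}

\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\pa{\partial}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cK{\mathcal{K}}
\newcommand\cL{\mathcal{L}}
\newcommand\cM{\mathcal{M}}
\newcommand\cO{\mathcal{O}}
\newcommand\cP{\mathcal{P}}
\newcommand\cR{\mathcal{R}}
\newcommand\cS{\mathcal{S}}
\newcommand\cU{\mathcal{U}}
\newcommand\cW{\mathcal{W}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\sS{\mathsf{S}}
\newcommand\bN{\mathbf{N}}
\newcommand\dG{\mathrm{d}\Gamma}
\newcommand\inn{\mathrm{in}}
\newcommand\out{\mathrm{out}}
\newcommand\Hf{H_{\mathrm{f}}}
\newcommand\supp{\operatorname{supp}}
\newcommand\ad{\operatorname{ad}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
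\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}

\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\begin{document}

\title[Interacting fields on Lorentzian scattering spaces]{The adiabatic limit and the scattering matrix of interacting quantum fields on Lorentzian scattering spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the renormalized perturbation series of a massive scalar field with polynomial interaction, built from the Feynman propagator of a Lorentzian scattering metric on $\RR^n$. We prove that every order has a limit when the interaction is switched on in all of spacetime, and that the interacting in- and out-vacua lie in one representation. For rapidly decaying, not necessarily small, perturbations of Minkowski space of dimension at least four, we construct a unitary scattering matrix. The proof uses the compactified spacetime as a parameter space for renormalized products, and then removes the vacuum polarization by a normal form.
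\end{abstract}

\maketitle

\section{Introduction}
In this paper we construct the scattering theory of an interacting massive scalar field, to all orders in the coupling constant, on a class of non-stationary spacetimes. Vasy \cite{Vasy} proved that the wave operator of a non-trapping Lorentzian scattering metric is essentially self-adjoint, and obtained the Feynman propagator as a boundary value of its resolvent. The reason for wanting such a theorem, see \cite{DS,Der}, is that it singles out the function to be put on the lines of Feynman diagrams. It does not say whether the resulting expansion exists. The diagrams have to be renormalized, and their vertices have to be integrated over the whole spacetime. These integrals do not converge absolutely, and there is no momentum space in which to define them.

Let $M$ be the radial compactification of $\RR^n=\RR_t\times\RR^d_x$, $d\geq1$, and write $y=(t,x)$. A Lorentzian sc-metric is a metric $g_{\mu\nu}dy^\mu dy^\nu$ with $g_{\mu\nu}\in C^\infty(M)$, of signature $(-,+,\ldots,+)$ up to the boundary. We assume that
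\begin{equation}\label{eq:hyp}
dt\ \text{is timelike on}\ M,\qquad \pa_t\ \text{is timelike on}\ \pa M.
\end{equation}
There is no smallness assumption, and $g$ need not tend to the Minkowski metric $\eta$ at infinity. If it does, and $n\leq 4$, then global hyperbolicity suffices to arrange \eqref{eq:hyp}, see Remark~\ref{rem:time}.

Let $\phi$ be the real quantum field of mass $m>0$. Its in- and out-vacua $\Omega_\inn,\Omega_\out$ belong to a dense Fr\'echet subspace $\cD$ of a Fock space, described below. The interaction is a finite sum $\cL=\sum c_k\phi^k$ with $c_k\in\lambda\RR[[\lambda]]$, for instance $\lambda\phi^4$. Let $T$ denote the locally covariant, renormalized time-ordered products of Hollands and Wald. For real $\chi\in C_c^\infty(\RR^n)$ and smeared Wick powers $\Phi_i=\phi^{k_i}(f_i)$, $f_i\in C_c^\infty(\RR^n)$, put
$$
\sS(\chi)=Te^{-i\cL(\chi)},\qquad
R_\chi(\Phi_1,\ldots,\Phi_r)=\sS(\chi)^{-1}T\big(\Phi_1\cdots\Phi_r\,e^{-i\cL(\chi)}\big).
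$$
The $R_\chi$ are the interacting fields and their time-ordered products. We call a sequence of cutoffs $\chi$ {\em adiabatic} if $|\pa^\alpha\chi|\leq C_\alpha\la y\ra^{-|\alpha|}$ uniformly, and on each compact set $\chi$ is eventually equal to $1$. An example is $\chi_0(y/j)$ with $\chi_0=1$ near $0$. All series in $\lambda$ are formal, and bounds and limits refer to each coefficient.

\begin{thm}\label{thm:main}
Suppose $g$ is a Lorentzian sc-metric satisfying \eqref{eq:hyp}. Let $\cO_\chi$ be any finite product of operators $R_\chi(\Phi_1,\ldots,\Phi_r)$. Along every adiabatic sequence the following converge, to limits independent of the sequence:
\begin{enumerate}
\item the in-in correlations $\la\Omega_\inn,\cO_\chi\Omega_\inn\ra$;
\item the in-out correlations $\la\Omega_\out,\sS(\chi)\cO_\chi\Omega_\inn\ra/\la\Omega_\out,\sS(\chi)\Omega_\inn\ra$;
\item the vacuum persistence probability $|\la\Omega_\out,\sS(\chi)\Omega_\inn\ra|^2$.
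\end{enumerate}
Moreover, there are unit vectors $\Psi_\inn,\Psi_\out\in\cD[[\lambda]]$ and operators $\hat R(\Phi_1,\ldots,\Phi_r)$ on $\cD[[\lambda]]$ such that, with $\hat\cO$ the corresponding product, the limits are
$$
\la\Psi_\inn,\hat\cO\Psi_\inn\ra,\qquad
\frac{\la\Psi_\out,\hat\cO\Psi_\inn\ra}{\la\Psi_\out,\Psi_\inn\ra},\qquad
|\la\Psi_\out,\Psi_\inn\ra|^2.
$$
\end{thm}

When $\cO_\chi$ has one factor, (ii) is the Gell-Mann--Low formula. Its coefficients are the sums of renormalized diagrams without vacuum components, with the Feynman propagator on each line. In Theorem~\ref{thm:S} we show in addition that if $n\geq4$ and $g-\eta$ is Schwartz, then after mass renormalization the interacting field has free limits as $t\to\pm\infty$, related by a unitary scattering matrix.

On Minkowski space the corresponding results are the adiabatic limit theorems of Epstein and Glaser \cite{EG1,EG2}; see Duch \cite{Duch} for massless fields and Fredenhagen and Lindner \cite{FL} for thermal states. Hollands \cite{Hol} treated de Sitter space. All of these works use the symmetry of the background. On general globally hyperbolic spacetimes, Brunetti and Fredenhagen \cite{BF} and Hollands and Wald \cite{HW1,HW2,HW3} solved the ultraviolet problem. Their work gives the algebra of interacting fields, but no distinguished states or amplitudes. If $g$ is exactly flat in the past, an interacting in-state can be obtained from \cite{EG1} and the time-slice property \cite{CF}. We know of no earlier all-order result on (ii), (iii) or the scattering matrix for a curved spacetime without symmetry. In his recent account of the in-out formalism, Derezi\'nski \cite{Der} assumes that the interaction decays in time, and states the expectation that the in-out expansions can be renormalized and are equivalent to the in-in ones. Theorem~\ref{thm:main} confirms this for our spacetimes, with no decay of the interaction. On the classical side, Feynman propagators and scattering on asymptotically flat spacetimes are studied in \cite{GHV,GW2,Vasy,Taira,Mol}, and \cite{GHV} also solves semilinear equations with Feynman boundary conditions.

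The key observation is that the translates of a sc-metric form a smooth family over the {\em compact} manifold $M$. Hollands and Wald showed that renormalized products depend smoothly on the metric. Applied to this family, their theorem yields symbol estimates at infinity. We use these estimates for a renormalized interaction Hamiltonian, smeared in time as in \cite{FL}. A time-dependent unitary transformation then removes the terms which create particles from the vacuum, up to a Schwartz remainder, and all remaining integrals converge absolutely. This step combines the dressing transformation of Faddeev and Hepp \cite{Fad,Hepp} with the idea behind the adiabatic theorem for extended systems \cite{BDF}. The treatment of the free field follows G\'erard and Wrochna \cite{GW1,GW2}.

We finally comment on the scope. The interaction need not be renormalizable by power counting. Nothing is claimed about summing the series in $\lambda$. The assumption $m>0$ is essential to the proof. We do not treat underlying manifolds other than $\RR^n$, which \cite{Vasy} allows, or the scattering matrix for slowly decaying metrics.

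\section{Background}
Let $\rho=\la y\ra^{-1}$, a boundary defining function of $M$. We write $\Psi^{k,l}$ for the families of operators $b(t,x,D_x)$ on $\RR^d$ with $b\in\rho^{-l}C^\infty(M;S^k(\RR^d))$. This is the scattering calculus, cf.\ \cite[Section~2]{Vasy}, with $t$ as a parameter. It is closed under composition, transposition, complex conjugation and asymptotic summation. Principal symbols are taken modulo $\Psi^{k-1,l-1}$, and $\pa_t$ lowers $l$ by one. We write $\equiv$ for equality modulo {\em residual} operators, whose kernels are Schwartz in $(t,x,x')$.

The map $(s,y)\mapsto s+y$ extends to a smooth map $M\times\RR^n\to M$, with $s+y=s$ for $s\in\pa M$. Hence
$$
g_s(y)=g(s+y),\qquad s\in M,
$$
is a smooth family of metrics on $\RR^n$. By \eqref{eq:hyp} they have uniformly bounded propagation speed, and the level sets of $t$ are Cauchy surfaces. To have a parameter space without boundary, we pull back by the projection of the sphere $\mathbb S^n$ onto the ball $M$. {\em Parameter derivatives} are derivatives on this sphere. Vector fields tangent to $\pa M$ lift to smooth vector fields, so a function $f(s)$ with bounded parameter derivatives satisfies
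\begin{equation}\label{eq:symbol}
|\pa_s^\alpha f(s)|\leq C_\alpha\la s\ra^{-|\alpha|},\qquad s\in\RR^n.
\end{equation}

\begin{rem}\label{rem:time}
Suppose $g=\eta$ on $\pa M$, $g$ is globally hyperbolic, and $n\leq4$. Then \eqref{eq:hyp} holds after a compactly supported change of coordinates. Indeed, let $\tau$ be a bounded function with timelike differential \cite{BS}, oriented like $t$ near infinity. Then $t'=t+C\chi_0(y/R)\tau$, with $0\leq\chi_0\leq1$, has timelike differential if first $C$ and then $R$ are large. Take a vector field $Y$ with $Yt'=1$, equal to $\pa_t$ off a compact set. Its flow gives coordinates $(t',x')$ which, off a compact set, differ from $(t,x)$ only at large positive times, by a fixed compactly supported diffeomorphism of $\RR^d$. For $d\leq3$ the group of such diffeomorphisms is connected \cite{Smale,Cerf}, so this one can be undone in a bounded time interval.
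\end{rem}

We next state what we use from renormalization theory. Call a compactly supported distribution $f$ on $(\RR^n)^k$ {\em admissible} if its wave front set contains no covector $(\zeta_1,\ldots,\zeta_k)$ with all $\zeta_i$ in the closed forward cone, or all in the closed backward cone. Given a quasi-free Hadamard state $\omega$, the $*$-algebra $\cW(g)$ consists of finite sums of normal ordered products ${:}\phi^{\otimes k}{:}_\omega(f)$ with $f$ admissible, modulo the field equation. Products and changes of $\omega$ are given by Wick's theorem. Both are sequentially continuous for H\"ormander's convergence with a fixed wave front cone, and smooth $f$ are sequentially dense \cite{BF,HW1}.

By \cite{HW2}, and \cite{HW3} for general dimension, there are symmetric time-ordered products of Wick powers, with values in $\cW(g)$, defined for all globally hyperbolic $g$, with $T\phi(f)=\phi(f)$ and the following properties. We fix any such choice.

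(T1) They are covariant under isometries preserving orientation and time orientation.

(T2) For $J$ a sum of smeared Wick powers, multiplied by formal parameters, let $\sS[J]=Te^{-iJ}$. It is unitary for real $J$, and
$$
\sS[J_1+J_2+J_3]=\sS[J_1+J_2]\,\sS[J_2]^{-1}\,\sS[J_2+J_3]
$$
if $\supp J_1$ does not meet the causal past of $\supp J_3$.

(T3) For every quasi-free Hadamard state $\omega$,
$$
T\prod_i\phi^{k_i}(y_i)=\sum_{0\leq j_i\leq k_i}\prod_i\binom{k_i}{j_i}\ \omega\Big(T\prod_i\phi^{k_i-j_i}(y_i)\Big)\,{:}\prod_i\phi^{j_i}(y_i){:}_\omega .
$$

(T4) Let $g_s$ be a smooth finite-dimensional family of metrics, with quasi-free states $\omega_s$. Suppose that every covector $(\sigma,\zeta_1,\zeta_2)$ in the wave front set of the two-point function, as a distribution in $(s,y_1,y_2)$, has $(y_1,\zeta_1;y_2,\zeta_2)$ in the Hadamard relation of $g_s$. Then $\omega_s(T\prod_{i\leq r}\phi^{k_i}(y_i))$ is smooth in $s$, and its wave front set in $(s,y_1,\ldots,y_r)$ contains no covector $(\sigma,\zeta_1,\ldots,\zeta_r)$ with all $\zeta_i$ in the closed forward cone, or all in the closed backward cone. In particular it contains none with all $\zeta_i=0$.

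Property (T4) is a weakened form of the smoothness axiom of \cite{HW2,HW3}. By (T2), elements localized in causally disjoint regions commute, and
\begin{equation}\label{eq:causal}
\begin{aligned}
&\sS[J+J']\,\sS[J]^{-1}\ \text{depends on $J$ only near the causal future of}\ \supp J',\\
&\sS[J]^{-1}\,\sS[J+J']\ \text{depends on $J$ only near the causal past of}\ \supp J'.
\end{aligned}
\end{equation}

Finally we need a class of operators on the bosonic Fock space $\cF$ over $L^2(\RR^d)$. Let $\Omega$ be the Fock vacuum, $\bN$ the number operator, and $\Gamma,\dG$ the usual second quantizations. The Fr\'echet spaces $\cD\subset\cE\subset\cF$ are defined by the norms $\la\Psi,G_k\Psi\ra^{1/2}$, where
$$
G_k=(1+\bN)^k(1+\dG(h^k)),
$$
with $h=1+|D|^2+|x|^2$ for $\cD$ and $h=1+|D|^2$ for $\cE$. A family of operators on these spaces is {\em bounded} if it is equicontinuous.

Choose a real $\vartheta\in C_c^\infty((-1,1)^d)$ with $\sum_{x\in\ZZ^d}\vartheta(\cdot-x)^2=1$, and put
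$$
e_\nu=(2\pi)^{-d/2}\vartheta(\cdot-x)e^{ip\cdot(\cdot-x)},\qquad \nu=(x,p)\in\ZZ^d\times\ZZ^d.
$$
Then $\sum_\nu|\la e_\nu,f\ra|^2=\|f\|^2$. The topology of $\cD$ is also given by the $\ell^2$ norms of the coefficients $\Psi(\nu_1,\nu_2,\ldots)$, weighted by powers of $1+\bN+\sum(|p_i|+|x_i|)$. For $\cE$ one omits the $|x_i|$.

A {\em kernel of type} $(k,l)$, $k+l\geq1$, is a tempered distribution on $(\RR^d)^k\times(\RR^d)^l$, symmetric in each group of variables. We write $K(\nu;\nu')$ for its coefficients, where now $\nu=(\nu_1,\ldots,\nu_k)$ and $\nu'=(\nu_1',\ldots,\nu'_l)$, and identify it with the Wick monomial
$$
\sum K(\nu;\nu')\,a^*(e_{\nu_1})\cdots a^*(e_{\nu_k})\,a(e_{\nu'_1})\cdots a(e_{\nu'_l}).
$$
It is {\em pure} if $k=0$ or $l=0$. Let $E=1+\sum|p_i|$ and $E'=1+\sum|p'_j|$, and let $\Delta$ be one plus the diameter of the set of all positions $x_i,x'_j$. We denote by $\cK$ the finite sums of kernels such that for every $N$ there are $N',C$ with
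\begin{equation}\label{eq:K}
|K(\nu;\nu')|\leq C\Delta^{-N}\min\big\{(E')^{N'}E^{-N},\ E^{N'}(E')^{-N}\big\}.
\end{equation}
An element is {\em local at $x$} if \eqref{eq:K} holds with $x$ added to the set of positions. Local elements may also have a constant term. A family is {\em bounded} if the types and $N',C$ can be chosen uniformly. A sequence {\em converges} if it is bounded and each coefficient converges.

\begin{lemma}\label{lem:K}
\begin{enumerate}
\item The commutator of two elements of $\cK$, computed by Wick's theorem with the constant term discarded, lies in $\cK$. If one of them is local at $x$, so is the full commutator. Products of elements local at $x$ are local at $x$.
\item Local elements, and elements of $\cK$ without pure terms, act continuously on $\cD$ and on $\cE$.
\end{enumerate}
These operations preserve boundedness and convergence, the latter being strong convergence in (ii).
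\end{lemma}

\begin{proof}
Each term of a commutator has the form $\sum_\mu K_1(\nu^1;\nu'^1,\mu)K_2(\mu,\nu^2;\nu'^2)$, where $\mu$ is a non-empty tuple. Apply the first bound in \eqref{eq:K} to $K_1$, and then to $K_2$ with an exponent large enough to absorb the resulting power of the momenta in $\mu$. The two sets of positions overlap, so $\Delta\leq2\Delta_1\Delta_2$. The sum over the positions in $\mu$ converges as soon as one index is uncontracted or one factor is local. This gives the first bound for the sum, and the second follows by taking adjoints. Uncontracted products of local elements are immediate.

For (ii) let $w(\nu)$ be $1+\sum(|p_i|+|x_i|)$ in the case of $\cD$, and $1+\sum|p_i|$ in the case of $\cE$. By \eqref{eq:K}, for each $N$ there is $N'$ such that $w(\nu)^N|K(\nu;\nu')|w(\nu')^{-N'}$ has bounded row and column sums. Schur's test applies. The weight of a union of tuples is at most the product of their weights, and the passage to Fock space costs a power of $1+\bN$. The last statement follows by dominated convergence.
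\end{proof}

For kernels depending on $t$ we write $K\in\cK^l$ if, for each $j$, the kernels $\la(t,x)\ra^{j-l}\pa_t^jK(t)$ are bounded in $\cK$. Here $x$ is any one of the positions; the choice is immaterial because of the factor $\Delta^{-N}$. Convergence in $\cK^l$ includes all $t$-derivatives. The proof above gives $[\cK^l,\cK^{l'}]\subset\cK^{l+l'}$ modulo constants. Pure elements of $\cK^{-\infty}=\bigcap\cK^l$ are Schwartz functions of all variables. If $B\in\Psi^{1,l}$, then $\dG(B)\in\cK^l$, by integration by parts in $\la e_\nu,Be_{\nu'}\ra$.

\section{The free field and the interaction Hamiltonian}
Write $g^{-1}=g^{00}(\pa_t+X)^2+\gamma^{jk}\pa_j\pa_k$ with $X=v\cdot\pa_x$, and put
$$
\kappa=-(|g|^{1/2}g^{00})^{-1},\qquad L=-\pa_j|g|^{1/2}\gamma^{jk}\pa_k+m^2|g|^{1/2}.
$$
By \eqref{eq:hyp}, $\kappa$ and $\gamma^{jk}$ are positive on $M$. With $\varpi$ the canonical momentum, the Klein--Gordon equation $P\phi=0$ reads
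\begin{equation}\label{eq:Ham}
\pa_t\phi=\kappa\varpi-X\phi,\qquad \pa_t\varpi=X^T\varpi-L\phi.
\end{equation}
Let $\ell=|g|^{1/2}(\gamma^{jk}\xi_j\xi_k+m^2)$ and $\epsilon(\xi)=(|\xi|^2+m^2)^{1/2}$. The following is a version of the approximate diagonalization of \cite{GW1,GW2}.

\begin{prop}\label{prop:diag}
There is a real symplectic $2\times2$ matrix $F(t)$, with rows in $\Psi^{-1/2,0}$ and $\Psi^{1/2,0}$, such that the substitution $(\phi,\varpi)=F(q_1,q_2)$, $a=(q_1+iq_2)/\sqrt2$, turns \eqref{eq:Ham} into
$$
i\pa_ta=Ba+r\bar a.
$$
Here $r=r^T$ is residual, and $B=B^*\in\Psi^{1,0}$ has principal symbol $v\cdot\xi+(\kappa\ell)^{1/2}$. For $g=\eta$ we have $F=\operatorname{diag}(\epsilon^{-1/2},\epsilon^{1/2})$, $B=\epsilon(D)$ and $r=0$. If $g-\eta$ is Schwartz, the symbols of $F$ and $B$ differ from these by symbols rapidly decreasing in $y$.
\end{prop}

\begin{proof}
The relation $\varpi=-i\Lambda\phi$ is preserved by \eqref{eq:Ham}, up to residual errors, if
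\begin{equation}\label{eq:Riccati}
\Lambda\kappa\Lambda-L+i(\pa_t\Lambda-\Lambda X-X^T\Lambda)\equiv0.
\end{equation}
Start with $\Lambda=\Lambda^T$ of principal symbol $(\ell/\kappa)^{1/2}$. The error is in $\Psi^{1,-1}$ and equals its transpose. If the error has symbol $e$ of order $(k,l)$, add to $\Lambda$ the symmetrized quantization of $-e/(2(\kappa\ell)^{1/2})$. The new error has order $(k-1,l-1)$. Asymptotic summation solves \eqref{eq:Riccati}.

Write $\Lambda=\Lambda_1+i\Lambda_2$ with $\Lambda_j$ real and symmetric. The same iteration gives a real symmetric $C\in\Psi^{-1/2,0}$, with positive principal symbol, such that $C\Lambda_1C\equiv1$. Then $C'=(\Lambda_1C+C\Lambda_1)/2\equiv\Lambda_1C$ is a real symmetric parametrix of $C$. Put
$$
F=\begin{pmatrix}1&0\\ \Lambda_2&1\end{pmatrix}
\begin{pmatrix}1&C\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\-C'&1\end{pmatrix}
\begin{pmatrix}1&C\\0&1\end{pmatrix}
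\begin{pmatrix}0&-1\\1&0\end{pmatrix}
\equiv\begin{pmatrix}C&0\\ \Lambda_2C&\Lambda_1C\end{pmatrix}.
$$
Each factor is exactly symplectic, so the new equation is Hamiltonian, which means $B=B^*$ and $r=r^T$. Since $F(f,-if)\equiv(Cf,-i\Lambda Cf)$, \eqref{eq:Riccati} says that $r\equiv0$ and $B\equiv C'(\kappa\Lambda-iX)C-iC'\pa_tC$. For $g=\eta$ all the corrections vanish. If $g-\eta$ is Schwartz they decrease rapidly in $y$.
\end{proof}

The free Hamiltonian on $\cF$ is thus
$$
H_0(t)=\dG(B(t))+Q(t),\qquad Q(t)=\tfrac12\int r(t,x,x')\,a^*(x)a^*(x')\,dx\,dx'+\text{adjoint}.
$$

\begin{lemma}\label{lem:U0}
$H_0$ has a unitary propagator $\cU_0(t,t')$ preserving $\cD$, and each seminorm of it is polynomially bounded in $(t,t')$. If $g-\eta$ is Schwartz, it is uniformly bounded on $\cE$.
\end{lemma}

\begin{proof}
Let $U(t,t')$ be the unitary propagator of $B$. Since $[B,D_j]\in\Psi^{1,-1}$ and $[B,x_j]\in\Psi^{0,0}$, the energy
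$$
\sum_{|\alpha|+|\beta|\leq k}\|(x/\la t\ra)^\alpha D^\beta U(t,t')f\|^2
$$
has logarithmic derivative $O(\la t\ra^{-1})$. This gives polynomial bounds for $\Gamma(U)$ on $\cD$. If $g-\eta$ is Schwartz, $[B,D_j]$ decreases rapidly in $t$, so Sobolev norms stay bounded.

The operator $\tilde Q(t)=\Gamma(U(0,t))Q(t)\Gamma(U(t,0))$ again has Schwartz kernels. Therefore $\pm i[\tilde Q(t),G_k]\leq C_k\la t\ra^{-2}G_k$. The same holds for the compressions of $\tilde Q$ to $\bN\leq j$, uniformly in $j$. These are bounded operators. Their propagators are uniformly bounded in each norm by Gronwall's inequality, and they converge as $j\to\infty$ by Duhamel's formula.
\end{proof}

Since $H_0(t)\Omega=Q(t)\Omega$ decreases rapidly in $\cD$, the limits $\Omega_{\inn/\out}=\lim_{t\to\mp\infty}\cU_0(0,t)\Omega$ exist, and
\begin{equation}\label{eq:freevac}
\cU_0(t,0)\Omega_{\inn/\out}-\Omega=O(|t|^{-\infty})\ \text{in}\ \cD,\qquad t\to\mp\infty.
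\end{equation}
These are the free in- and out-vacua. The states they define do not depend on the choices made, because $F$ is determined up to residual terms. Both are Gaussian vectors, so $\la\Omega_\out,\Omega_\inn\ra\neq0$ and normalized matrix elements between them obey Wick's theorem, see \cite[Chapter~11]{DG}.

\begin{rem}
Write $-iG_F$ for the time-ordered in-out two-point function. For $f\in C_c^\infty$, the function $u=G_Ff$ solves $Pu=f$. By \eqref{eq:freevac} its positive frequency part vanishes as $t\to-\infty$, and its negative frequency part as $t\to+\infty$. These are the conditions defining the Feynman propagator in \cite{GW2}. For short-range asymptotically Minkowski metrics, Taira \cite{Taira} identified it with the boundary value of the resolvent studied in \cite{Vasy}.
\end{rem}

Translating symbols by $s\in M$ gives a matrix $F_s$ for the metric $g_s$. Let $\cP_sf$ be the solution of the Klein--Gordon equation of $g_s$ with Cauchy data $F_s(0)(f,-if)/\sqrt2$ at time $0$. The field of $g_s$ acts on $\cF$ by
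\begin{equation}\label{eq:modes}
\phi(y)=\sum_\nu\Big(u_\nu(y)\,a(e_\nu)+\overline{u_\nu(y)}\,a^*(e_\nu)\Big),\qquad u_\nu=\cP_se_\nu,
\end{equation}
and $\Omega$ defines a quasi-free state $\omega_s$. By \eqref{eq:Riccati}, $\cP_sf$ solves the first order equation $(\pa_t+X+i\kappa\Lambda)u=0$ modulo smoothing operators. Geometric optics with parameters, see \cite[Section~5.1]{Dui}, shows that $\cP_s$ is a Fourier integral operator depending smoothly on $s$, associated with one half of the null cone. Thus every covector $(\sigma,\zeta,\xi)$ in the wave front set of its kernel, in the variables $(s,y,x')$, has $\xi\neq0$ and has $\zeta\neq0$ in that half. For the same reason the two-point functions $\cP_s\cP_s^*$ satisfy the hypothesis of (T4).

\begin{lemma}\label{lem:local}
Let $f(s,y_1,\ldots,y_r)$ have compact support and the wave front property in the conclusion of (T4), and let $\psi(y_1,\ldots,y_r)$ be smooth. Insert \eqref{eq:modes} in
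$$
\int f\psi\ {:}\phi^{j_1}(y_1)\cdots\phi^{j_r}(y_r){:}_{\omega_s}\,dy_1\cdots dy_r.
$$
The resulting kernels, and each of their parameter derivatives, are local at $0$, boundedly in $s$. Each constant $C$ in \eqref{eq:K} is bounded by a seminorm of $\psi$.
\end{lemma}

\begin{proof}
A coefficient $K(\nu;\nu')$ is a sum of pairings of $f\psi$ with products of functions $\bar u_{\nu_i}$ and $u_{\nu'_j}$. We call these factors legs. Each leg is evaluated at one of the points $y_i$.

By a partition of unity we may assume that $f$ is supported near one point $(s^0,y_1^0,\ldots,y_r^0)$. Choose closed convex cones $\cC_i$, containing no line, slightly larger than the causal cones at $y_i^0$ in which the frequencies of $\bar u_\nu$ lie. If the support is small, the hypothesis on $f$ gives the following. The Fourier transform in $y$ of any parameter derivative of $f\psi$ is polynomially bounded, and it decreases rapidly in a conic neighborhood of $\pm(\cC_1\times\cdots\times\cC_r)$.

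Localize a leg $\bar u_\nu$, $\nu=(x,p)$, near $y^0_i$, and let $\zeta$ be its frequency. The Fourier transform of any parameter derivative of this leg is $O(\la x\ra^{-\infty}\la p\ra^{N_0})$ for some $N_0$. It is $O((\la x\ra\la p\ra\la\zeta\ra)^{-\infty})$ outside the {\em main region}
$$
\zeta\in\cC_i,\qquad c|p|\leq|\zeta|\leq|p|/c,
$$
for some $c>0$. For bounded $x$ this restates the wave front property of $\cP_s$. For large $x$, the Cauchy data of $u_\nu$ are $O((\la x\ra\la p\ra)^{-\infty})$ in $C^\infty$ on the relevant compact set, because the kernel of $F_s$ is smooth and rapidly decreasing off the diagonal. The legs $u_{\nu'}$ satisfy the same bounds with $-\cC_i$.

Write the pairing as an integral over the frequencies of all legs. It decreases rapidly in all positions, and it is bounded by a fixed power of $E+E'$. It remains to prove rapid decay in $E$ when $E'\leq\delta E$, for a small $\delta>0$; the opposite case is symmetric. The part of the integral where some leg is outside its main region and has $|p|+|\zeta|\geq\delta E$ is $O(E^{-\infty})$. In the remaining part, all legs have frequency $O(\delta E)$, except for legs $\bar u_\nu$ in their main regions. At least one of the latter has $|p|$ comparable to $E$. Since the $\cC_i$ are convex and contain no line, these frequencies cannot cancel. The total frequency is therefore within $O(\delta E)$ of a point of $\cC_1\times\cdots\times\cC_r$ of size comparable to $E$. For small $\delta$ the Fourier transform of $f\psi$ is $O(E^{-\infty})$ there.
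\end{proof}

For fixed $s$ the same proof applies, uniformly, to a sequence of admissible $f$ converging in H\"ormander's sense. Take $s=(t,0)$. By Lemma~\ref{lem:K} and density, \eqref{eq:modes} extends to a $*$-representation $\pi_t$ of $\cW(g)$ on $\cD$, by local elements. It satisfies
$$
\pi_t(\,\cdot\,)=\cU_0(t,0)\,\pi_0(\,\cdot\,)\,\cU_0(0,t),
$$
since this holds for the linear field. We omit $\pi_0$ from the notation, as we did in Theorem~\ref{thm:main}.

Fix a real $\theta\in C^\infty(\RR)$, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. Let $\theta_t(y)=\theta(y^0-t)$, where $y^0$ is the time coordinate, and put
$$
\sS_t=\sS(\chi\theta_t),\qquad H_\chi(t)=\pi_t\big(i(\pa_t\sS_t)\sS_t^{-1}\big).
$$
Then $\sS_t=1$ for $t\ll0$ and $\sS_t=\sS(\chi)$ for $t\gg0$. The operator $H_\chi(t)$ is Hermitian, and $\cU_0(t,0)\sS_t$ solves the Schr\"odinger equation for $H_0+H_\chi$.

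\begin{prop}\label{prop:H}
\begin{enumerate}
\item Modulo constants, $H_\chi$ converges in $\cK^0$ along an adiabatic sequence. Each $H_\chi$ lies in $\cK^{-\infty}$ and vanishes for large $|t|$.
\item Suppose $\Phi_1,\ldots,\Phi_r$ are supported in $\{t_1<y^0<t_2-1\}$. Then
$$
O=\sS_{t_1}R_\chi(\Phi_1,\ldots,\Phi_r)\sS_{t_1}^{-1}\in\cW(g)[[\lambda]]
$$
is independent of $\chi$, provided $\chi=1$ on a sufficiently large ball.
\end{enumerate}
\end{prop}

\begin{proof}
We have $i(\pa_t\sS_t)\sS_t^{-1}=\sum_{x\in\ZZ^d}H_{t,x}$, where
$$
H_{t,x}=T\Big(\cL\big(\chi\,\vartheta(\cdot-x)^2\,\pa_t\theta_t\big)\,e^{-i\cL(\chi\theta_t)}\Big)\,\sS(\chi\theta_t)^{-1}.
$$
Put $s=(t,x)$. The causal future of the support of $\vartheta(\cdot-x)^2\pa_t\theta_t$ meets $\supp\theta_t$ within a fixed distance of $s$. By \eqref{eq:causal} we may therefore multiply $\chi\theta_t$ by a fixed cutoff centered at $s$.

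Now translate by $s$. By (T1), each coefficient of $H_{t,x}$ becomes a fixed polynomial in time-ordered products for $g_s$, smeared with fixed test functions multiplied by $\chi(s+\cdot)$. The representation $\pi_t$ becomes \eqref{eq:modes}, with all positions shifted by $x$. We apply (T3), (T4) and Lemma~\ref{lem:local} to each factor, taking for $\psi$ a product of copies of $\chi(s+\cdot)$, and we multiply the factors using Lemma~\ref{lem:K}. A $t$-derivative is either a derivative in the parameter, estimated by \eqref{eq:symbol}, or falls on $\chi$. In both cases it gains $\la s\ra^{-1}$. Hence $\la s\ra^j\pa_t^j\pi_t(H_{t,x})$ is local at $x$, boundedly in $s$ and $\chi$. Summing over $x$ gives boundedness in $\cK^0$. Each summand is eventually independent of $\chi$, locally uniformly in $t$, which gives convergence. For fixed $\chi$ the summands vanish for large $|s|$. This proves (i).

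For (ii) we use the generating function $\sS(\chi)^{-1}\sS[\cL(\chi)+J]$ of the $R_\chi$. By \eqref{eq:causal} we may replace $\chi$ by $\chi\theta_{t_2}$ in it. The generating function of $O$ is then
$$
\big(\sS_{t_2}\sS_{t_1}^{-1}\big)^{-1}\big(\sS[\cL(\chi\theta_{t_2})+J]\,\sS_{t_1}^{-1}\big).
$$
Again by \eqref{eq:causal}, in both factors we may replace $\chi$ by $\chi'=\chi(1-\theta_{t_1-2})$. So the generating function equals $\sS(\chi'\theta_{t_1})R'\,\sS(\chi'\theta_{t_1})^{-1}$, where
$$
R'=\sS(\chi'\theta_{t_2})^{-1}\sS[\cL(\chi'\theta_{t_2})+J].
$$
Since $\chi'=0$ for $y^0\leq t_1-3$, the element $R'$ is localized in a fixed compact set and depends on $\chi$ only there. Using a fixed large cutoff, write $\chi'\theta_{t_1}=\chi_1+\chi_2$ with $\chi_2$ supported far away. By \eqref{eq:causal}, $\sS(\chi_1)^{-1}\sS(\chi_1+\chi_2)$ is localized in a set causally disjoint from that of $R'$, and so commutes with $R'$. The generating function is thus $\sS(\chi_1)R'\,\sS(\chi_1)^{-1}$, which involves $\chi$ only on a fixed compact set.
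\end{proof}

\section{The normal form and the adiabatic limit}
The limit of $H_\chi$ is not an operator on $\cF$, since its pure terms do not decay in space. These terms also do not decay in time. We now remove them. On kernels of type $(k,0)$, the derivation $\pa_t+i[\dG(B),\,\cdot\,]$ acts as
$$
\cM=\pa_t+i(B_1+\cdots+B_k),
$$
where $B_j$ is $B$ acting in the variable $x_j$.

\begin{lemma}\label{lem:hom}
Let $w_\chi$ be a convergent sequence in $\cK^0$ of type $(k,0)$. There is a convergent sequence $\alpha_\chi$ in $\cK^0$, of the same type, such that $\cM\alpha_\chi-w_\chi$ converges in $\cK^l$ for every $l$. If $w_\chi$ lies in $\cK^{-\infty}$ and vanishes for large $|t|$, so does $\alpha_\chi$.
\end{lemma}

\begin{proof}
A kernel of type $(k,0)$ is in $\cK^l$ exactly when it is a smooth function with
$$
|\pa_t^j\pa_x^\beta w|\leq C\la(t,x_1)\ra^{l-j}\big(1+\operatorname{diam}\{x_1,\ldots,x_k\}\big)^{-N}
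$$
for all $j,\beta,N$. We may ignore the symmetry and symmetrize at the end.

Where $\pa_t$ is timelike, it does not annihilate any non-zero causal covector. By \eqref{eq:hyp}, therefore, $v\cdot\xi+(\kappa\ell)^{1/2}\geq c\la\xi\ra$ for large $|y|$. Change this symbol for bounded $y$, if necessary, to obtain a symbol $b$ with $b\geq c\la\xi\ra$ everywhere. Define
$$
Gw=-i\sum_{x\in\ZZ^d}\Big(\sum_{j=1}^kb(t,x,D_{x_j})\Big)^{-1}\big(\vartheta(x_1-x)^2w\big).
$$
The inverses here are Fourier multipliers, with coefficients frozen at $x$.

Let $w\in\cK^l$, and translate the summand with index $x$ to the origin. It is then $O(\la(t,x)\ra^l)$ in $\cS(\RR^{dk})$. By Taylor's formula, the translate of $B-b(t,x,D)$ is $O(\la(t,x)\ra^{-1})$ as an operator on $\cS$. In both statements each $t$-derivative gains a further factor $\la(t,x)\ra^{-1}$. Hence $G$ preserves $\cK^l$, and
$$
\cM G=1-\cR,\qquad\cR:\cK^l\to\cK^{l-1}.
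$$
With $\chi_0\in C_c^\infty(\RR^n)$ equal to $1$ near $0$, put
$$
\alpha_\chi=Gw_\chi+\sum_{j\geq1}\big(1-\chi_0(\delta_jt,\delta_jx_1)\big)\,G\cR^jw_\chi.
$$
Since the $w_\chi$ form a bounded set, we can choose $\delta_j\to0$, independently of $\chi$, so that this is an asymptotic sum with uniform bounds. The sum is locally finite, and $G$ and $\cR$ preserve convergence and do not increase supports in $t$. If $w_\chi\in\cK^{-\infty}$, every term is in $\cK^{-\infty}$, and hence so is the asymptotic sum.
\end{proof}

\begin{prop}\label{prop:NF}
Given an adiabatic sequence, there are Hermitian series $A_\chi(t)$, $V_\chi(t)$ and real scalar series $c_\chi(t)$, all $O(\lambda)$, such that
\begin{equation}\label{eq:NF}
e^{iA_\chi}(H_0+H_\chi)e^{-iA_\chi}+i(\pa_te^{iA_\chi})e^{-iA_\chi}=H_0+V_\chi+c_\chi
\end{equation}
on $\cD$. For each $\chi$ they are local and vanish for large $|t|$. The sequences $A_\chi$ and $V_\chi$ converge in $\cK^0$, and the pure terms of $V_\chi$ converge in every $\cK^l$.
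\end{prop}

\begin{proof}
The left hand side of \eqref{eq:NF} is
$$
\sum_{k\geq0}\frac{(i\ad A_\chi)^k}{k!}(H_0+H_\chi)-\sum_{k\geq0}\frac{(i\ad A_\chi)^k}{(k+1)!}\,\pa_tA_\chi.
$$
Write $A_\chi=\sum\lambda^jA_j$. The coefficient of $\lambda^j$, $j\geq1$, has the form
$$
W_j-\pa_tA_j-i[\dG(B),A_j]-i[Q,A_j],
$$
where $W_j$ is Hermitian and involves only $H_0$, $H_\chi$ and $A_1,\ldots,A_{j-1}$. By induction, Proposition~\ref{prop:H} and Lemma~\ref{lem:K}, $W_j$ converges in $\cK^0$ modulo constants. For each $\chi$ it lies in $\cK^{-\infty}$ and vanishes for large $|t|$. Apply Lemma~\ref{lem:hom} to each of its finitely many terms of type $(k,0)$, and let $A_j$ be the sum of the solutions and their adjoints. The commutator $[Q,A_j]$ converges in every $\cK^l$, because $Q\in\cK^{-\infty}$. So the pure terms of the coefficient of $\lambda^j$ have the stated property. We put its constant term into $c_\chi$ and the rest into $V_\chi$.
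\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Denote the limits of $A_\chi,V_\chi$ by $A,V$. By Lemma~\ref{lem:K}, the $V_\chi(t)$ are bounded on $\cD$, uniformly in $t$ and $\chi$, and converge strongly to $V(t)$. Let $\cU_\chi(t,t')$ and $\cU(t,t')$ be the propagators of $H_0+V_\chi$ and $H_0+V$, defined by their Dyson series. They are unitary. For fixed $t,t'$ the $\cU_\chi(t,t')$ are bounded on $\cD$ and converge strongly to $\cU(t,t')$.

Consider the unitary series
$$
\cZ_\chi(t)=e^{i\int_{-\infty}^tc_\chi}\,e^{iA_\chi(t)}\,\cU_0(t,0)\,\sS_t,\qquad\cZ_\chi=\cZ_\chi(0).
$$
By \eqref{eq:NF}, $\cZ_\chi(t)=\cU_\chi(t,0)\cZ_\chi$. For $t\ll0$ it equals $\cU_0(t,0)$. For $t\gg0$ it equals $e^{i\Theta_\chi}\cU_0(t,0)\sS(\chi)$, where $\Theta_\chi=\int c_\chi$. Hence
\begin{align*}
\Psi_\inn^\chi&:=\cZ_\chi\Omega_\inn=\cU_\chi(0,t)\,\cU_0(t,0)\Omega_\inn,&&t\ll0,\\
\Psi_\out^\chi&:=e^{-i\Theta_\chi}\cZ_\chi\sS(\chi)^*\Omega_\out=\cU_\chi(0,t)\,\cU_0(t,0)\Omega_\out,&&t\gg0.
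\end{align*}
The first vector is the sum over $j\geq0$ of
$$
(-i)^j\int_{0>t_1>\cdots>t_j}\cU_0(0,t_1)V_\chi(t_1)\,\cU_0(t_1,t_2)\cdots V_\chi(t_j)\,\cU_0(t_j,0)\Omega_\inn\,dt_1\cdots dt_j.
$$
Only the pure creation terms of $V_\chi$ contribute to $V_\chi(t)\Omega$. By Proposition~\ref{prop:NF} and \eqref{eq:freevac},
$$
V_\chi(t_j)\,\cU_0(t_j,0)\Omega_\inn=O(\la t_j\ra^{-\infty})\ \text{in}\ \cD,\qquad t_j\leq0,
$$
uniformly in $\chi$. All other times lie between $t_j$ and $0$. By Lemma~\ref{lem:U0} the other factors therefore cost only a power of $\la t_j\ra$ in each seminorm. By dominated convergence, $\Psi^\chi_\inn$ converges in $\cD[[\lambda]]$ to a unit vector $\Psi_\inn$. In the same way $\Psi^\chi_\out\to\Psi_\out$. The same estimate shows that
\begin{equation}\label{eq:intvac}
\Psi_{\inn/\out}=\lim_{t\to\mp\infty}\cU(0,t)\Omega.
\end{equation}

With $t_1$ and $O$ as in Proposition~\ref{prop:H}(ii), we have
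$$
\cZ_\chi R_\chi\cZ_\chi^*=\cU_\chi(0,t_1)\,\big(e^{i\ad A_\chi(t_1)}\pi_{t_1}(O)\big)\,\cU_\chi(t_1,0).
$$
Here $\pi_{t_1}(O)$ is local and eventually independent of $\chi$. By Lemma~\ref{lem:K} these operators are bounded on $\cD$ and converge strongly to
\begin{equation}\label{eq:Rhat}
\hat R=\cU(0,t_1)\,\big(e^{i\ad A(t_1)}\pi_{t_1}(O)\big)\,\cU(t_1,0).
\end{equation}
Consequently $\hat\cO_\chi=\cZ_\chi\cO_\chi\cZ_\chi^*$ is bounded and converges strongly to $\hat\cO$. Finally,
$$
\la\Omega_\inn,\cO_\chi\Omega_\inn\ra=\la\Psi^\chi_\inn,\hat\cO_\chi\Psi^\chi_\inn\ra,\qquad
\la\Omega_\out,\sS(\chi)\cO_\chi\Omega_\inn\ra=e^{-i\Theta_\chi}\la\Psi^\chi_\out,\hat\cO_\chi\Psi^\chi_\inn\ra.
$$
The real phase $\Theta_\chi$, which need not converge, drops out of (ii) and (iii). The denominator in (ii) is an invertible series, since its constant term is $\la\Omega_\out,\Omega_\inn\ra\neq0$. This proves convergence and the formulas for the limits. Two adiabatic sequences can be interlaced into one, so the limits do not depend on the sequence.
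\end{proof}

\section{The scattering matrix}
From now on $g-\eta$ is Schwartz. Write $\hat\phi(f)=\hat R(\phi(f))$ for the interacting field; by \eqref{eq:Rhat} it also acts on $\cE[[\lambda]]$. Let $P_0$ be the Klein--Gordon operator of $\eta$, and $\phi_0$ its free field on $\cF$. For a real smooth solution $u$ of $P_0u=0$ with compactly supported Cauchy data, put $f_t=P_0(\theta_tu)$. This test function is supported in $\{t-1\leq y^0\leq t\}$, and $\phi_0(f_t)$ does not depend on $t$. The following is the asymptotic condition of Lehmann, Symanzik and Zimmermann, together with asymptotic completeness.

\begin{thm}\label{thm:S}
Suppose $n\geq4$, $g$ satisfies \eqref{eq:hyp}, and $g-\eta$ is Schwartz. There are $\delta m^2,\phi_*\in\lambda\RR[[\lambda]]$ and $Z\in1+\lambda\RR[[\lambda]]$, independent of $g$, such that the following holds for the interaction $\cL+\delta m^2\phi^2$. There are unitary operators $W_\inn,W_\out$ on $\cE[[\lambda]]$ with $W_{\inn/\out}\Omega=\Psi_{\inn/\out}$, and for every $u$ as above
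$$
\hat\phi(f_t)-\phi_*\int f_t\,dy\ \longrightarrow\ Z^{1/2}\,W_{\inn/\out}\,\phi_0(f_0)\,W_{\inn/\out}^*,\qquad t\to\mp\infty,
$$
in the sense of matrix elements between vectors of $\cE$. In particular, the scattering matrix $W_\out^*W_\inn$ is unitary.
\end{thm}

Taking these limits one at a time expresses the matrix elements of $W_\out^*W_\inn$ through the quantities in Theorem~\ref{thm:main}(ii) and (iii). The scattering matrix is thus independent of our auxiliary choices, up to an overall phase.

Mark the objects belonging to $\eta$ by $\flat$, and let $\Hf=\dG(\epsilon)$. The limit $H^\flat$ of $H^\flat_\chi$ is invariant under time and space translations. On time-independent kernels, the operator $G$ of Lemma~\ref{lem:hom} is then an exact inverse of $\cM$. Hence $A^\flat$ and $V^\flat$ are translation invariant, $V^\flat$ has no pure terms, and $\Psi^\flat_\inn=\Omega$. By \eqref{eq:Rhat} and (T1), the translations of $\hat\phi^\flat$ are generated by $\Hf+V^\flat$ and the momentum $\mathbf P=\dG(D)$.

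\begin{lemma}\label{lem:mass}
For a suitable $\delta m^2$ there is a Hermitian, translation invariant $A'\in\lambda\cK[[\lambda]]$, without pure terms, such that
$$
e^{iA'}(\Hf+V^\flat)e^{-iA'}=\Hf+V',
$$
where $V'$ has only terms of type $(k,l)$ with $k,l\geq2$. The one-particle component of $e^{iA'}\hat\phi^\flat(f)\Omega$ is $z(D)\phi_0(f)\Omega$. Here $z=1+O(\lambda)$ has polynomially bounded coefficients, and $Z=|z|^2$ is constant.
\end{lemma}

\begin{proof}
On translation invariant kernels of type $(k,1)$, the commutator with $\Hf$ is the Fourier multiplier $\sum\epsilon(p_j)-\epsilon(\sum p_j)$ in the creation variables. Since $(\sum\epsilon(p_j))^2-|\sum p_j|^2\geq k^2m^2$, for $k\geq2$ we have
$$
\sum\epsilon(p_j)-\epsilon\Big(\sum p_j\Big)\geq\frac{3m^2}{2\sum\epsilon(p_j)}.
$$
So all derivatives of the reciprocal are polynomially bounded. Its matrix in the frame $e_\nu$ decreases rapidly in the differences of momenta, and to any given order in the differences of positions at the cost of a power of $E$. It therefore preserves \eqref{eq:K}. Commutators of elements without pure terms have no pure terms. The induction of Proposition~\ref{prop:NF} thus removes all terms of types $(k,1)$ and $(1,k)$ with $k\geq2$. It leaves
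$$
H'=\Hf+\dG(e(D))+V',
$$
where $e=\sum_{j\geq1}\lambda^je_j$ is real and smooth, with polynomially bounded derivatives.

The operator $H'$ preserves the sectors $\bN=0$, $\bN=1$ and $\bN\geq2$. Let $\iota(f)$ be the one-particle component of $e^{iA'}\hat\phi^\flat(f)\Omega$, in momentum space. By translation covariance, convolution of $f$ with $f'$ multiplies $\iota(f)$ by $\hat f'(\epsilon+e,p)$, understood as a Taylor series in $e$. Since convolution is commutative,
$$
\iota(f)(p)=z(p)\,(2\pi)^{-d/2}(2\epsilon)^{-1/2}\hat f(\epsilon+e,p)
$$
for a series $z=1+O(\lambda)$ independent of $f$. Testing on modulated bump functions shows that its coefficients are polynomially bounded.

Up to a constant, the sector $\bN=1$ thus contributes
\begin{equation}\label{eq:shell}
|z|^2\,\delta(p_0-\epsilon-e)/(2\epsilon)
\end{equation}
to the Fourier transform of the two-point function of $\hat\phi^\flat$. The sector $\bN=0$ contributes only at the origin. On $\bN\geq2$ we have $\Hf\geq\mathbf E:=(|\mathbf P|^2+4m^2)^{1/2}$, and $\mathbf E$ commutes with $H'$. So on this sector each Dyson term of $e^{-it(H'-\mathbf E)}$ extends holomorphically to $\operatorname{Im}t<0$, with polynomial bounds. The sector therefore contributes only in $p_0\geq(|p|^2+4m^2)^{1/2}$.

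The two-point function is Lorentz invariant. This follows from (T1) and Theorem~\ref{thm:main}(i), since a Lorentz transform of an adiabatic sequence is adiabatic. Hence \eqref{eq:shell} is Lorentz invariant.

Suppose $e_1=\cdots=e_{j-1}=0$. The coefficient of $\lambda^j$ in \eqref{eq:shell}, multiplied by the invariant function $p_0^2-\epsilon^2$, is $e_j\delta(p_0-\epsilon)$. It must be a multiple of the invariant measure, so $e_j=\beta/\epsilon$ for a real constant $\beta$. Adding $-\beta\lambda^j\phi^2$ to the interaction leaves the lower orders unchanged. In order $j$ it changes the term of type $(1,1)$ by $-\beta\,\dG(1/\epsilon)$, because $\int\pa_t\theta_t\,dy^0=1$. Inductively we obtain $e=0$. Invariance of \eqref{eq:shell} then says that $|z|^2$ is constant.
\end{proof}

The next lemma adapts the argument of Iorio and O'Carroll \cite{IO} for weak pair potentials. Let $w_{ij}=\la x_i-x_j\ra^{-d}$.

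\begin{lemma}\label{lem:Moller}
Let $d\geq3$. The operators $e^{it\Hf}e^{-it(\Hf+V')}$ and their inverses are bounded on $\cE$, and converge strongly as $t\to\pm\infty$. Moreover, $w_{12}e^{-it\Hf}\Psi\to0$ in $L^2$ for $\Psi\in\cE$ with $\bN\geq2$.
\end{lemma}

\begin{proof}
Put $\epsilon_j=\epsilon(D_{x_j})$, and let $N_0$ be a large even integer. By stationary phase, the kernel of $e^{-it\epsilon_1}\epsilon_1^{-N_0}$ is $O(\la t\ra^{-d/2})$. The same is true of the kernel of $e^{-it(\epsilon_1+\epsilon_2)}(\epsilon_1\epsilon_2)^{-N_0}$ in the variable $x_1-x_2$, uniformly in the total momentum. Indeed, in both cases the Hessian of the phase is at least $c\epsilon_1^{-3}$ and its higher derivatives are bounded. The constants on unit balls in momentum thus grow polynomially, and they can be summed. Since $\la x\ra^{-d}\in L^2$, we get
\begin{equation}\label{eq:disp}
\|w_{12}e^{-it(\epsilon_1+\epsilon_2)}(\epsilon_1\epsilon_2)^{-N_0}w_{12}\|+\|w_{12}e^{-it\epsilon_1}\epsilon_1^{-N_0}w_{13}\|\leq C\la t\ra^{-d/2},
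\end{equation}
which is integrable. We claim that on each particle sector, with a fixed loss of derivatives,
\begin{enumerate}
\item $\Psi\mapsto w_{ij}e^{-it\Hf}\Psi$ maps $L^2$ to $L^2_tL^2$, and $Y\mapsto\int e^{it\Hf}w_{ij}Y(t)\,dt$ maps $L^2_tL^2$ to $L^2$;
\item $Y\mapsto\int_{t'<t}w_{ij}e^{-i(t-t')\Hf}w_{kl}Y(t')\,dt'$ is bounded on $L^2_tL^2$.
\end{enumerate}
The loss allows us to insert factors $\epsilon_j^{-N_0}$, since every derivative of $w_{ij}$ is $O(w_{ij})$.

Statement (i) follows from \eqref{eq:disp} by the $TT^*$ argument. If the two pairs in (ii) intersect, (ii) follows from \eqref{eq:disp} and Young's inequality, since the evolutions of the remaining particles can be moved to the outside. If the pairs are disjoint, say $(12)$ and $(34)$, the factors belonging to them commute. The matrix element of the integrand between $\Psi'$ and $\Psi$, at time difference $t$, is then at most
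$$
\|w_{34}e^{it(\epsilon_3+\epsilon_4)}(\epsilon_3\epsilon_4)^{-N_0}\Psi'\|\ \|w_{12}e^{-it(\epsilon_1+\epsilon_2)}(\epsilon_1\epsilon_2)^{-N_0}\Psi\|.
$$
By (i) its integral is $O(\|\Psi'\|\|\Psi\|)$. So the convolution in (ii) has a bounded symbol, and Plancherel's theorem in $t$ proves (ii). The constants do not depend on the number of particles. Commuting with derivatives gives the same estimates in all Sobolev norms.

By \eqref{eq:K} and the proof of Lemma~\ref{lem:K}, a coefficient of $V'$ acts on each sector as a sum of operators $w_{ij}Kw_{kl}$, with $K$ continuous on $\bigcap_kH^k$. The number of terms and their bounds grow polynomially in $\bN$. Let $\Psi_j(t)$ be the coefficients of $e^{-it(\Hf+V')}\Psi$ for $t\geq0$. Duhamel's formula, (i) and (ii) show inductively that $w_{kl}\Psi_j$ is square integrable in $t$, in every norm of $\cE$. By the second part of (i), $e^{it\Hf}\Psi_j(t)$ is then bounded and convergent. Negative times are the same.

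The coefficients of the inverse of a series $1+O(\lambda)$ are polynomials in its coefficients, so they too are bounded and convergent. Finally, $\|w_{12}e^{-it\Hf}\Psi\|$ is square integrable and uniformly continuous in $t$, so it tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:S}]
Choose $\delta m^2$ and $Z$ by Lemma~\ref{lem:mass}. By translation invariance, $\la\Omega,\hat\phi^\flat(f)\Omega\ra=\phi_*\int f$ for some $\phi_*$.

We first compare $g$ with $\eta$. For any $\delta>0$, use $s=s'/|s'|^{1+\delta}$ to parametrize a neighborhood of infinity by $s'$ near $0$. By Proposition~\ref{prop:diag}, $g_s$ and $F_s$ are smooth in $s'$ and take their Minkowski values at $s'=0$. So (T4) and Lemma~\ref{lem:local} apply to this family. They show that the kernels in the proof of Proposition~\ref{prop:H}, with $\chi=1$, differ from their Minkowski values by $O(|s'|)=O(|s|^{-1/\delta})$, together with their $t$-derivatives. Thus $\lim H_\chi-H^\flat\in\cK^{-\infty}$.

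If $\alpha\in\cK^l$ is of type $(k,0)$ and $\cM\alpha\in\cK^{-\infty}$, then $(\sum\epsilon_j)\alpha\in\cK^{l-1}$, and so $\alpha\in\cK^{l-1}$. Hence such an $\alpha$ lies in $\cK^{-\infty}$. Induction on the order in $\lambda$ now gives
$$
A-A^\flat\in\cK^{-\infty},\qquad V-V^\flat\in\cK^{-\infty}.
$$

The generators $H_0(t)+V(t)$ and $\Hf+V^\flat$ therefore differ by $O(\la t\ra^{-\infty})$ on $\cE$. By Lemma~\ref{lem:U0}, the coefficients of $\lambda^j$ in their propagators are $O(\la t\ra^j)$ on $\cE$. So $\cU(0,t)e^{-it(\Hf+V^\flat)}$ and its inverse have integrable derivatives, and they converge. Together with Lemmas~\ref{lem:mass} and \ref{lem:Moller}, this shows that the strong limits
$$
W'_{\inn/\out}=\lim_{t\to\mp\infty}\cU(0,t)\,e^{-iA'}e^{-it\Hf}
$$
exist on $\cE[[\lambda]]$, and so do the limits of the inverses. Thus $W'_{\inn/\out}$ are unitary. They map $\Omega$ to $\Psi_{\inn/\out}$ by \eqref{eq:intvac}, and for $\Psi\in\cE$
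\begin{equation}\label{eq:asympt}
e^{iA'}\cU(t,0)W'_{\inn/\out}\Psi-e^{-it\Hf}\Psi\to0\ \text{in}\ \cE,\qquad t\to\mp\infty.
\end{equation}

Now use \eqref{eq:Rhat} with $t_1=t-2$, and put
$$
X_t=e^{iA'}\cU(t_1,0)\Big(\hat\phi(f_t)-\phi_*\int f_t\Big)\cU(0,t_1)e^{-iA'}.
$$
Decompose $f_t=\sum_x\vartheta(\cdot-x)^2f_t$. By the proof of Proposition~\ref{prop:H}(ii), the element $O$ belonging to each piece is a fixed expression translated by $(t,x)$, and it is linear in that piece. By Lemmas~\ref{lem:local} and \ref{lem:K}, $X_t$ is then a sum over $x$ of elements local at $x$. Each constant in \eqref{eq:K} is bounded by $\beta_x(t)$, a $C^k$ norm of the corresponding piece. As above, each summand differs from its Minkowski value by $O(\la(t,x)\ra^{-\infty})$. We may therefore replace $X_t$ by $X_t^\flat$, which has no constant term.

The Sobolev norms of $u$ are bounded in time, and $u$ tends to zero uniformly with all its derivatives. So $\beta(t)$ is bounded in $\ell^2$ and tends to $0$ in $\ell^\infty$. The terms of $X^\flat_t$ which are not pure thus tend to $0$ on $\cE$. The pure terms have kernels bounded in $\ell^2$ with any weight $(E\Delta)^N$, or $(E'\Delta)^N$. In particular $X^\flat_t$ is bounded on $\cE$.

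By \eqref{eq:asympt} it remains to compute the limit of $\la e^{-it_1\Hf}\Psi,X^\flat_te^{-it_1\Hf}\Psi'\ra$. A pure term with at least two legs contains a factor $w_{12}$, so its contribution tends to $0$ by Lemma~\ref{lem:Moller}. The term of type $(1,0)$ is determined by the one-particle component of $X^\flat_t\Omega$. By Lemma~\ref{lem:mass} this component is $e^{-it_1\epsilon}z(D)\phi_0(f_0)\Omega$. The term of type $(0,1)$ is the adjoint. The limit is therefore the matrix element of
$$
a^*\big(z(D)\phi_0(f_0)\Omega\big)+a\big(z(D)\phi_0(f_0)\Omega\big)=Z^{1/2}\,\Gamma(z/|z|)\,\phi_0(f_0)\,\Gamma(z/|z|)^*.
$$
The series $\Gamma(z/|z|)$ is unitary on $\cE[[\lambda]]$ and fixes $\Omega$. Taking $W_{\inn/\out}=W'_{\inn/\out}\Gamma(z/|z|)$ completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BDF} S. Bachmann, W. De Roeck and M. Fraas, The adiabatic theorem and linear response theory for extended quantum systems, {\em Comm. Math. Phys.} 361 (2018), 997--1027.
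\bibitem{BS} A. N. Bernal and M. S\'anchez, Smoothness of time functions and the metric splitting of globally hyperbolic spacetimes, {\em Comm. Math. Phys.} 257 (2005), 43--50.
\bibitem{BF} R. Brunetti and K. Fredenhagen, Microlocal analysis and interacting quantum field theories: renormalization on physical backgrounds, {\em Comm. Math. Phys.} 208 (2000), 623--661.
\bibitem{Cerf} J. Cerf, {\em Sur les diff\'eomorphismes de la sph\`ere de dimension trois}, Lecture Notes in Math. 53, Springer, 1968.
\bibitem{CF} B. Chilian and K. Fredenhagen, The time slice axiom in perturbative quantum field theory on globally hyperbolic spacetimes, {\em Comm. Math. Phys.} 287 (2009), 513--522.
\bibitem{Der} J. Derezi\'nski, In-out approach to quantum fields. Abstract formalism and applications to curved spacetimes, arXiv:2612.42040.
\bibitem{DG} J. Derezi\'nski and C. G\'erard, {\em Mathematics of Quantization and Quantum Fields}, Cambridge University Press, 2013.
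\bibitem{DS} J. Derezi\'nski and D. Siemssen, Feynman propagators on static spacetimes, {\em Rev. Math. Phys.} 30 (2018), 1850006.
\bibitem{Duch} P. Duch, Weak adiabatic limit in quantum field theories with massless particles, {\em Ann. Henri Poincar\'e} 19 (2018), 875--935.
\bibitem{Dui} J. J. Duistermaat, {\em Fourier Integral Operators}, Birkh\"auser, 1996.
\bibitem{EG1} H. Epstein and V. Glaser, The role of locality in perturbation theory, {\em Ann. Inst. H. Poincar\'e A} 19 (1973), 211--295.
\bibitem{EG2} H. Epstein and V. Glaser, Adiabatic limit in perturbation theory, in {\em Renormalization Theory} (Erice, 1975), Reidel, 1976, 193--254.
\bibitem{Fad} L. D. Faddeev, On the separation of self-action and scattering effects in perturbation theory, {\em Dokl. Akad. Nauk SSSR} 152 (1963), 573--576.
\bibitem{FL} K. Fredenhagen and F. Lindner, Construction of KMS states in perturbative QFT and renormalized Hamiltonian dynamics, {\em Comm. Math. Phys.} 332 (2014), 895--932.
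\bibitem{GHV} J. Gell-Redman, N. Haber and A. Vasy, The Feynman propagator on perturbations of Minkowski space, {\em Comm. Math. Phys.} 342 (2016), 333--384.
\bibitem{GW1} C. G\'erard and M. Wrochna, Hadamard property of the in and out states for Klein--Gordon fields on asymptotically static spacetimes, {\em Ann. Henri Poincar\'e} 18 (2017), 2715--2756.
\bibitem{GW2} C. G\'erard and M. Wrochna, The massive Feynman propagator on asymptotically Minkowski spacetimes, {\em Amer. J. Math.} 141 (2019), 1501--1546.
\bibitem{Hepp} K. Hepp, {\em Th\'eorie de la renormalisation}, Lecture Notes in Physics 2, Springer, 1969.
\bibitem{Hol} S. Hollands, Correlators, Feynman diagrams, and quantum no-hair in deSitter spacetime, {\em Comm. Math. Phys.} 319 (2013), 1--68.
\bibitem{HW1} S. Hollands and R. M. Wald, Local Wick polynomials and time ordered products of quantum fields in curved spacetime, {\em Comm. Math. Phys.} 223 (2001), 289--326.
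\bibitem{HW2} S. Hollands and R. M. Wald, Existence of local covariant time ordered products of quantum fields in curved spacetime, {\em Comm. Math. Phys.} 231 (2002), 309--345.
\bibitem{HW3} S. Hollands and R. M. Wald, Conservation of the stress tensor in perturbative interacting quantum field theory in curved spacetimes, {\em Rev. Math. Phys.} 17 (2005), 227--311.
\bibitem{IO} R. J. Iorio and M. O'Carroll, Asymptotic completeness for multi-particle Schroedinger Hamiltonians with weak potentials, {\em Comm. Math. Phys.} 27 (1972), 137--145.
\bibitem{Mol} M. Molodyk, Classical and quantum scattering of massive Klein--Gordon fields in asymptotically flat spacetimes, arXiv:2610.17819.
\bibitem{Smale} S. Smale, Diffeomorphisms of the 2-sphere, {\em Proc. Amer. Math. Soc.} 10 (1959), 621--626.
\bibitem{Taira} K. Taira, Limiting absorption principle and equivalence of Feynman propagators on asymptotically Minkowski spacetimes, {\em Comm. Math. Phys.} 388 (2021), 625--655.
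\bibitem{Vasy} A. Vasy, Essential self-adjointness of the wave operator and the limiting absorption principle on Lorentzian scattering spaces, {\em J. Spectr. Theory} 10 (2020), 439--461; arXiv:1712.09650.
\end{thebibliography}

\end{document}
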